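\documentclass[12pt]{scrartcl}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\addtokomafont{section}{\rmfamily}
\addtokomafont{subsection}{\rmfamily}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}{\mathrm{mod}}
\newcommand{\TN}{\mathrm{TN}}
\newcommand{\ii}{\mathrm{i}}
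\newcommand{\jj}{\mathrm{j}}
\newcommand{\kk}{\mathrm{k}}

\title{\rmfamily Gray manifolds of every even Euler characteristic and of unbounded coindex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\footnotesize
\begin{center}\textbf{Abstract}\end{center}
\noindent
We show that every even integer is the Euler characteristic of infinitely many compact strict nearly Kähler $6$-manifolds, and that $S^2\times S^4$ carries infinitely many nearly Kähler metrics. We also show that the coindex of such a metric, as a critical point of the Einstein--Hilbert functional, is not bounded in terms of the underlying manifold. The examples come from a gluing theorem that inserts Taub--NUT spaces along pseudoholomorphic curves in a circle quotient.

\textit{MSC (2020):} 53C25, 53C29, 58J50.

\textit{Keywords:} nearly Kähler, Einstein metrics, $G_2$-cones, coindex, collapse.
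\end{abstract}

\section{Introduction}

A \emph{Gray manifold} is a compact connected strict nearly Kähler manifold of dimension $6$, scaled to have Einstein constant $5$. Gray manifolds are the links of cones with holonomy contained in $G_2$ \cite{baer}, and examples are scarce. The simply connected ones in the literature are the four homogeneous spaces $S^6$, $S^3\times S^3$, $\mathbb{CP}^3$, $F_{1,2}$ \cite{butruille} and two cohomogeneity one structures on $S^6$ and $S^3\times S^3$ found by L.~Foscolo and M.~Haskins \cite{FH}. See \cite[Sec.~10]{FHN26} for a recent account and \cite{CV} for finite quotients. The Euler characteristics of these spaces are $0$, $2$, $4$ and $6$.

This shortage also limits what is known about stability. The \emph{coindex} of an Einstein metric counts the tt-directions in which the Hessian of the Einstein--Hilbert functional is positive. On a Gray manifold it is at least $b_2+b_3$, by a theorem of U.~Semmelmann, C.~Wang and M.~Y.-K.~Wang \cite{SWW}. P.~Schwahn \cite{schwahn} proved that equality holds on the four homogeneous spaces, and E.~Solé-Farré \cite{solefarre} found strict inequality on the inhomogeneous $S^3\times S^3$. One would like to know which Betti numbers occur, and whether topology controls the coindex from above.

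The Euler characteristic of a closed orientable $6$-manifold is even. Our first result says that for Gray manifolds there is no other restriction.

\begin{thm}\label{thm1}
Every even integer is the Euler characteristic of infinitely many pairwise non-isometric Gray manifolds. More precisely, there are infinitely many simply connected Gray manifolds with
\begin{itemize}
\item $b_2=2k-1$ and $b_3=0$, hence $\chi=4k$, for every $k\geq1$,
\item $b_2=m+1$ and $b_3=4m+4$, hence $\chi=-2m$, for every $m\geq0$.
\end{itemize}
For odd $k$, infinitely many of the former admit a free involutive automorphism. For $k=1$ they are diffeomorphic to $S^2\times S^4$.
\end{thm}

Foscolo and Haskins conjectured that $S^2\times S^4$ has no nearly Kähler structure of cohomogeneity one. Our structures on it have smaller prescribed symmetry, and their free quotients are rational homology spheres. The second result answers the question about the coindex.

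\begin{thm}\label{thm2}
The manifold $(S^2\times S^4)\#(S^3\times S^3)\#(S^3\times S^3)$ carries Gray structures of arbitrarily large coindex.
\end{thm}

Both follow from a general construction. Let $X$ be a simply connected Gray manifold with fundamental form $\omega$. Let $G$ be a compact group of automorphisms with a normal circle subgroup that acts freely, and let $\xi$ be the generator of period $2\pi$. Define $\sgn:G\to\{\pm1\}$ by $g_*\xi=\sgn(g)\xi$. Put $B=X/S^1$ and let $e_0\in H^2(B;\Z)$ be the Euler class. The orthogonal complement of $\xi$ and $J\xi$ descends to a subbundle $\mathcal D\subset TB$ with a complex structure. A \emph{horizontal curve} is a nonempty closed embedded surface $\Sigma\subset B$, possibly disconnected, whose tangent planes are complex lines in $\mathcal D$. For a $G$-invariant horizontal curve we consider three conditions.
\begin{enumerate}[(A)]
\item $X$ has no nonzero $G$-invariant Killing field, and every $G$-invariant coclosed $2$-form $b$ with $\Delta b=12b$ is a multiple of $\omega$.
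\item No nonzero function on $\Sigma$ satisfies $\Delta_\Sigma f=12f$ and $g^*f=\sgn(g)f$ for all $g\in G$.
\item Some class $e\in H^2(B\setminus\Sigma;\Z)$ has value $1$ on every oriented linking sphere of $\Sigma$ and satisfies $g^*e=\sgn(g)e$ for all $g\in G$.
\end{enumerate}
The circle bundle over $B\setminus\Sigma$ with Euler class $Ne_0+e$ restricts to the Hopf bundle on the linking spheres. Adding $\Sigma$ as a set of fixed points therefore gives a closed $6$-manifold $M_N$. It is simply connected, has $\chi(M_N)=\chi(\Sigma)$, and is acted on by an extension $G_N$ of $G/S^1$ by the circle.

\begin{thm}\label{glue}
Assume \textup{(A)}, \textup{(B)} and \textup{(C)}. For all large $N$, the manifold $M_N$ carries a $G_N$-invariant Gray structure with the following properties.
\begin{enumerate}[\upshape(i)]
\item $N\Vol(M_N)\to\Vol(X)$ as $N\to\infty$.
\item $(M_N,G_N)$ satisfies \textup{(A)}, and all eigenforms of $\Delta$ with eigenvalue at most $12$ are circle invariant.
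\item The coindex is at least the number of eigenvalues of $\Delta_\Sigma$ in $[0,6)$.
\end{enumerate}
\end{thm}

For the homogeneous $S^3\times S^3$ and a suitable circle, $B$ is the unit tangent bundle of $S^3$, and horizontal curves arise from surfaces of constant mean curvature $1/\sqrt3$. Spheres give the positive Euler characteristics, and long tori of revolution give Theorem~\ref{thm2}. Property (ii) allows us to apply the construction twice, which gives the negative Euler characteristics.

Transversally to $\Sigma$ the new metrics look like the Taub--NUT space \cite{GH}. In physics this is the lift of a D6-brane to M-theory \cite{sen}, and M.~Atiyah and E.~Witten \cite{AW} described the homogeneous $G_2$-cones in these terms. Circle invariant $G_2$-metrics were studied in \cite{AS}. The closest precedents for our gluing are the collapsing K3 metrics of \cite{foscoloK3}, the collapsing circle bundles of \cite{FHN21}, and the insertion of Eguchi--Hanson spaces along associative submanifolds in \cite{JK}. From D.~Joyce \cite[Ch.~10--11]{joyce} we take the idea of working with a closed $3$-form and a closed $4$-form, and of relaxing the components of type $1$ and $7$ in the equation. On a cone the relaxed equation has a cokernel, which we remove by an integral identity.

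Section~\ref{sec:prelim} collects facts about cones and the local model. In Section~\ref{sec:approx} we build an approximate solution, and in Section~\ref{sec:spec} we study its small eigenvalues. Theorem~\ref{glue} is proved in Section~\ref{sec:deform}. Section~\ref{sec:examples} treats the three families of examples and proves Theorems~\ref{thm1} and~\ref{thm2}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Gray manifolds and their cones}

A Gray structure is an $\SU(3)$-structure $(g,J,\omega,\psi^++\ii\psi^-)$ with $d\omega=3\psi^+$ and $d\psi^-=-2\omega^2$. Automorphisms preserve all of these tensors. We write $\delta$ for the codifferential and $\Delta=d\delta+\delta d$.

For the following facts see \cite{bryant,joyce}. A positive $3$-form $\varphi$ in dimension $7$ defines a metric $g_\varphi$, a $4$-form $\Theta=\Theta(\varphi)=*\varphi$, and type decompositions of forms. For a $2$-form $A=A_7+A_{14}$ and a vector $Y$,
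\begin{gather}
*(A\wedge\varphi)=2A_7-A_{14},\qquad A_{14}\wedge\Theta=0,\qquad |Y^\flat\wedge\Theta|^2=3|Y|^2,\label{alg1}\\
\iota_Y\varphi\wedge\varphi=2Y^\flat\wedge\Theta,\qquad 4\,\iota_Y\varphi\wedge\Theta+3\,\varphi\wedge\iota_Y\Theta=0.\label{alg2}
\end{gather}
The derivative of $\Theta$ is $D\Theta_\varphi=*(\frac43\pi_1+\pi_7-\pi_{27})$. Hence there are a function $u(\dot\varphi)$ and a $1$-form $\alpha(\dot\varphi)$, pointwise linear in $\dot\varphi$, such that
\begin{equation}\label{DTheta}
D\Theta_\varphi(\dot\varphi)+u(\dot\varphi)\Theta-\alpha(\dot\varphi)\wedge\varphi=-*\dot\varphi.
\end{equation}
If $d\varphi=0$, then $\pi_7d\Theta=0$. If also $d\Theta=0$, then $\varphi$ is parallel, $g_\varphi$ is Ricci-flat, and $\Delta$ preserves types.

For a closed $6$-manifold $M$ put $CM=\R_+\times M$ and $R=r\partial_r$. A form $\beta$ on $CM$ has \emph{weight} $k$ if $\Lie_R\beta=k\beta$. If it is closed and $k\neq0$, then $\beta=d\iota_R\beta/k$. Norms and integrals of such forms are always taken on $\{r=1\}$. A \emph{closed pair} $(\varphi,\Xi)$ consists of a closed $3$-form of weight $3$ and a closed $4$-form of weight $4$. A Gray structure gives the closed pair
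\[\varphi_0=r^2dr\wedge\omega+r^3\psi^+,\qquad\Theta_0=\Theta(\varphi_0)=\tfrac12r^4\omega^2-r^3dr\wedge\psi^-.\]
Conversely, if $(\varphi,\Theta(\varphi))$ is a closed pair and $\nabla R=\mathrm{Id}$, then $g_\varphi$ is a cone with radius $|R|$ over a Gray manifold.

Two elementary computations hold for every cone metric $dr^2+r^2g$. First, for a $p$-form $b$ on $M$ and $k\neq0$,
\begin{equation}\label{coneeig}
d(r^kb)\text{ is coclosed}\iff\delta b=0\text{ and }\Delta b=k(k+5-2p)b.
\end{equation}
Second, write a closed pair as $(\dot\varphi,\dot\Xi)=(d(r^3b),d(r^4c))$, and let $\zeta=r^3dr\wedge\zeta_3+r^4\zeta_4$. Then $\dot\Xi+*\dot\varphi=\zeta$ is equivalent to
\begin{equation}\label{linear}
4c=\zeta_3+*db,\qquad(\delta d-12)b=*d\zeta_3-4*\zeta_4.
\end{equation}

\subsection{Eigenvalues and the coindex}

The coindex of a Gray manifold is the number of eigenvalues less than $10$ of the Lichnerowicz Laplacian $\Delta_L$ on tt-tensors. Let $E(\mu)$ be the $\mu$-eigenspace of $\Delta$ on coclosed primitive $(1,1)$-forms. By \cite[Lem.~3.1, 3.2]{schwahn}, for $0<a<6$ the tt-eigenspace of $\Delta_L$ for the eigenvalue $10-a$ is isomorphic to
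\[E(7-a+\sqrt{25-4a})\oplus E(7-a-\sqrt{25-4a})\oplus E(6-a).\]
The third summand runs through all $E(\mu)$ with $0<\mu<6$, and the second is $E(0)$ for $a=4$.

\begin{lem}\label{coindex}
The coindex of a Gray manifold is at least the number of eigenvalues in $[0,6)$ of $\Delta$ on coclosed $2$-forms.
\end{lem}
\begin{proof}
Let $b$ be coclosed with eigenvalue $k(k+1)$, where $0\leq k<2$. Then $r^kb$ is harmonic on the cone. Its part of type $7$ corresponds to a harmonic vector field $r^{k-2}Y$ with $Y$ parallel along the rays. For the cone connection restricted to the link, this means $\nabla^*\nabla Y=(k-2)(k+3)Y$. The coefficient is negative, so $Y=0$. Thus $b\wedge\Theta_0=0$, which says that $b$ is primitive of type $(1,1)$.
\end{proof}

We also use J.~Dodziuk's comparison theorem \cite{dodziuk}. If two metrics are $(1+\eta)$-bi-Lipschitz, their ordered eigenvalues on coclosed $p$-forms agree up to factors $1+O(\eta)$, with constants depending only on the dimension. The min-max proof applies equally to the forms invariant under a group of common isometries.

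\subsection{Horizontal curves}\label{sec:curves}

Let $\Sigma\subset B$ be a horizontal curve, oriented by $J$, and let $\hat\Sigma\subset X$ be its preimage. Put $\theta_0=\xi^\flat/|\xi|^2$, $F_0=d\theta_0$, and $\ell=|\xi|$ along $\Sigma$. We give the normal bundle $\nu$ of $\Sigma$ the metric $\ell^{-2}g_B$. At each point of $\hat\Sigma$ there is an $\SU(3)$-coframe
\[e^1+\ii e^2,\qquad\ell(\theta_0+\ii\,dx_1),\qquad\ell(dx_2+\ii\,dx_3),\]
where $(e^1,e^2)$ is a coframe of $\Sigma$ and the $x_i$ are orthonormal coordinates on $\nu$. They orient the linking spheres. Up to a universal sign, this is the orientation induced by those of $B$ and $\Sigma$.

Put $(\eta^1,\eta^2,\eta^3)=(dr,re^1,-re^2)$, and let $(ijk)$ always be cyclic. With $\omega_i=\theta_0\wedge dx_i+dx_{jk}$, the forms $\varphi_0$ and $\Theta_0$ are given along $C\hat\Sigma$ by
\begin{equation}\label{model}
-\eta^{123}+(r\ell)^2\sum_i\eta^i\wedge\omega_i,\qquad\tfrac12(r\ell)^4\omega_1^2-(r\ell)^2\sum_i\eta^{jk}\wedge\omega_i.
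\end{equation}
In particular $\iota_\xi\varphi_0$ and $\iota_\xi\Theta_0$, which are closed forms on $CB$, restrict to zero on $C\Sigma$. Moreover, $Y\mapsto\lambda_Y=\iota_Y\iota_\xi\varphi_0|_{C\Sigma}$ is an isomorphism from the sections of $\nu$ to the $1$-forms of weight $3$ on $C\Sigma$. By \eqref{model} and Cartan's formula,
\begin{equation}\label{mclean}
\Lie_Y\iota_\xi\varphi_0|_{C\Sigma}=d\lambda_Y,\qquad\Lie_Y\iota_\xi\Theta_0|_{C\Sigma}=-d*\lambda_Y,
\end{equation}
as in R.~McLean's deformation theory of special Lagrangians \cite{mclean}. If $Y$ is the velocity of a family of immersed horizontal curves, possibly noncompact, then $\lambda_Y$ is closed and coclosed. By \eqref{coneeig}, the function $f=\omega(\xi,Y)$ then solves $\Delta_\Sigma f=12f$.

\subsection{The Taub--NUT space}

On $\R^3\setminus0$ let $\rho=|x|$ and $V=1+\frac{\eps}{2\rho}$. Let $\vartheta$ be the $\mathrm U(2)$-invariant connection of the Hopf bundle $\C^2\setminus0\to\R^3\setminus0$, scaled to have period $2\pi\eps$, so that $d\vartheta=-*dV$. Let $\xi$ be the vertical field with $\vartheta(\xi)=1$. The tensors
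\[V|dx|^2+V^{-1}\vartheta^2,\qquad\omega_i=\vartheta\wedge dx_i+Vdx_{jk}\]
extend to a hyperkähler structure $\TN_\eps$ on $\C^2$. It is a rescaling of $\TN_1$. We put $s=\rho+\eps$ and $Z=\sum x_i\partial_{x_i}$. The forms
\[\tau_i=-x_i\vartheta+\Big(\frac12+\frac\eps{2\rho}\Big)\iota_Zdx_{jk},\qquad\tau_0=-\Big(\frac13+\frac\eps{4\rho}\Big)\vartheta\wedge\iota_Zdx_{123}\]
have norm $O(s)$ and satisfy $d\tau_i=\omega_i$ and $d\tau_0=\frac12\omega_1^2$. They are smooth on $\C^2$. Indeed, $\rho$ and the $x_i$ are quadratic polynomials there, and the terms of lowest homogeneity are multiples of the contractions of the Euler field with the flat Kähler forms and the flat volume form. Finally, $\Omega=d(\vartheta/V)$ is smooth, anti-self-dual and $\mathrm U(2)$-invariant, and it has norm $O(\eps s^{-2})$.

\begin{lem}\label{hardy}
There is a constant $C$ such that every compactly supported circle invariant form $\beta$ on $\TN_\eps$ satisfies
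\[\inf_{c\in\R}\|s^{-1}(\beta-c\,\Omega)\|_{L^2}\leq C\|(d+\delta)\beta\|_{L^2}.\]
\end{lem}
\begin{proof}
By scaling, let $\eps=1$. Hardy's inequality on $\R^3$, applied to $|\beta|$, gives $\|s^{-1}\beta\|\leq C\|\nabla\beta\|$. Let $H$ be the completion in the norm $\|\nabla\beta\|$. The curvature is $O(s^{-3})$, so the curvature term of the Weitzenböck formula is a compact quadratic form on $H$. Hence $d+\delta:H\to L^2$ has closed range, and it suffices to show that its kernel is $\R\Omega$.

The curvature term vanishes except on anti-self-dual $2$-forms, so an element of the kernel is a closed anti-self-dual $2$-form. Its contraction with $\xi$ is exact, so it equals $dh\wedge\vartheta+V{*dh}$ for an invariant function $h$. Closedness says that $Vh$ is harmonic on $\R^3\setminus0$. Since $h$ is bounded near $0$ and $s^{-1}dh$ is square integrable near infinity of $\R^3$, we obtain $Vh=c_1+c_2/\rho$. Thus $h$ is an affine function of $1/V$, and the form is a multiple of $\Omega$.
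\end{proof}

\section{The approximate solution}\label{sec:approx}

From now on we assume (A), (B), (C) and put $\eps=1/N$. Constants are independent of $N$. Unless stated otherwise, tensors are circle invariant and auxiliary choices are made $G$-equivariantly, which is possible by averaging.

\subsection{The manifolds $M_N$}

Identify a tubular neighbourhood $U\subset B$ of $\Sigma$ with a disc bundle in $\nu$ by the exponential map. We also write $U$ for its preimages in $X$ and $M_N$. Extend $\rho=|x|$ to a function on $B$ that is smooth and positive off $\Sigma$, and keep the notation $s=\rho+\eps$. Let $c_0$ be a cutoff function supported in $U$ and equal to $1$ near $\Sigma$. Let $c_\eps$ be a cutoff function of $\rho/\eps$ that vanishes for $\rho\leq\eps$ and equals $1$ for $\rho\geq2\eps$.

The dilations of $\nu$ lift horizontally to maps $m_z$, $0\leq z\leq1$, of $U\subset X$, generated by the horizontal lift of $Z$. Put $\vartheta_0=m_0^*\theta_0$. Then $d\vartheta_0=F_\Sigma$ is the pullback of $F_0|_\Sigma$, and $a_0=\theta_0-\vartheta_0$ is a smooth $1$-form on $U\subset B$ that vanishes along $\Sigma$.

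The normal connection extends the area form of the unit spheres in $\nu$ to a natural closed $2$-form on $\nu\setminus0$. By (C) we can represent $2\pi e$ by a closed form $F_1$ with $g^*F_1=\sgn(g)F_1$ which on $U\setminus\Sigma$ is half of that form plus a pullback from $\Sigma$. On $M_N$ we let $\xi$ denote the generator of period $2\pi\eps$. There is a connection $\theta$ on $M_N\setminus\Sigma$ with
\[\theta(\xi)=1,\qquad d\theta=F_0+\eps F_1.\]
On $U\setminus\Sigma$ the connection $\vartheta=\theta-a_0$ has curvature $F_\Sigma+\eps F_1$. It is therefore the fibrewise Hopf connection on a Hermitian bundle $W\to\Sigma$ of rank $2$ with $\mathfrak{su}(W)=\nu$, for a unitary connection that induces the normal connection. This identifies $U\subset M_N$ with a disc bundle in $W$ and defines the smooth structure.

Since $B\setminus\Sigma$ is simply connected, each $g\in G/S^1$ has a lift that multiplies $\theta$ by $\sgn(g)$, unique up to the circle action. These lifts act on $W$ by unitary or antiunitary bundle maps, and they form the group $G_N$. The fundamental group of $M_N\setminus\Sigma$ is generated by a fibre, which contracts in $M_N$. So $M_N$ is simply connected.

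Replacing $\theta_0$ by $\theta$ defines a pointwise isomorphism $T$ from invariant tensors on $X\setminus\hat\Sigma$ to invariant tensors on $M_N\setminus\Sigma$, and likewise on the cones. It commutes with $\Theta$ and satisfies
\begin{equation}\label{dT}
dT\beta=T(d\beta+\eps F_1\wedge\iota_\xi\beta).
\end{equation}

We view $W$ as a bundle with fibre $\TN_\eps$ and extend vertical tensors by means of the connection. Let
\[g_\md=g_\Sigma+\ell^2\big(V|dx|^2+V^{-1}\vartheta^2\big).\]
With $g_0$ the metric of $X$, define $g_\eps$ on $M_N$ to be $g_\md$ for $\rho\leq\sqrt\eps$ and $Tg_0$ for $\rho\geq2\sqrt\eps$, interpolated by a cutoff function of $\rho/\sqrt\eps$. Norms and Hodge stars on $M_N$ and $CM_N$ refer to $g_\eps$ and its cone metric unless indicated otherwise. We normalize the $L^2$-norm by
\[\|\beta\|^2=\eps^{-1}\int_{M_N}|\beta|^2.\]
On $U$ the normalized measure is comparable to $V\,d^3x\,\vol_\Sigma$.

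\subsection{Orders of magnitude}

Fix finitely many vector fields on $B$, not necessarily $G$-invariant, that span at least two dimensions at every point. We take each to be either supported away from $\Sigma$, or $c_0$ times the horizontal lift of a field on $\Sigma$. Lift them to $M_N$ horizontally, using $\theta$ in the first case and $\vartheta$ in the second. Let $\Lie_I$ denote a composition of $|I|$ Lie derivatives along these fields.

From here on, $\beta=O(w)$ means that $|s^j\nabla^j\Lie_I\beta|\leq C_{j,I}w$ for all $j$ and $I$. We use the same notation on $X\setminus\hat\Sigma$, with $\eps=0$. There it means that the bound persists under differentiation along vector fields tangent to $\hat\Sigma$.

Over a disc in $\Sigma$, trivialize $W$ by radial parallel transport. The horizontal lift of a coordinate field is then that field plus a combination of $\xi$ and the generators of $\SU(2)$. The coefficients are functions on the disc that are bounded in every $C^k$, and the generators are Killing fields of $\TN_\eps$ whose length is bounded on $U$. Together with the explicit form of $V$, this gives the following facts.
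\begin{enumerate}[(a)]
\item The metrics $\eps^{-2}g_\eps$ have uniformly bounded geometry. The curvature of $g_\eps$ is $O(s^{-2})$, and $\Lie_Ig_\eps=O(1)$.
\item On $U$ we have $g_\eps-g_\md=O(s)$. For $\rho\geq\eps$ we have $g_\eps-Tg_0=O(\eps/s)$ and $F_1=O(s^{-2})$, and both $T$ and $T^{-1}$ preserve orders.
\item On $U$ we have $d=d_v+d_h+d_c$, the sum of the fibrewise differential, the horizontal covariant differential, and contraction with the curvature. The operators $d_h$ and $d_c$ preserve orders, while $d_v$ loses a factor $s$. On the cone we count $r$ as a horizontal variable.
\end{enumerate}

\begin{lem}\label{primitive}
Let $\beta=O(\rho^{-b})$, with $0\leq b<1$, be a closed $G$-invariant form of positive weight on $C(X\setminus\hat\Sigma)$. On $U$ put
\[K\beta=\int_0^1m_z^*\iota_Z\beta\,\frac{dz}z=O(\rho^{1-b}).\]
Then $\beta-dK\beta$ is the pullback of a smooth closed form $\res\beta$ on $C\hat\Sigma$, which is the restriction if $\beta$ is smooth. If $\iota_\xi\res\beta=0$, then $\beta$ has a $G$-invariant primitive of the same weight which near $\hat\Sigma$ is $K\beta$ plus a pullback from $C\Sigma$.
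\end{lem}
\begin{proof}
The closed form $\beta-dK\beta$ is annihilated by $\iota_Z$, so it is pulled back from the sphere bundle. A nonzero component involving the directions of the spheres would grow at least like $\rho^{-1}$. So there is none, and being closed the form comes from $C\hat\Sigma$.

If $k$ is the weight, then $K\beta+\iota_R\res\beta/k$ is a primitive on $U$. Its difference from the global primitive $\iota_R\beta/k$ is closed of weight $k$, hence exact, so the two can be patched with $c_0$.
\end{proof}

\subsection{Construction of the closed pair}

Fix a nonzero $G$-invariant function $h\geq0$ on $X$ supported outside $U$, and put $\kappa=r^4h\omega^2$. We write $\kappa$ for $T\kappa$ as well. Consider a closed pair $(\varphi,\Xi)$ with $\varphi$ positive, a function $u$ of weight $0$, a $1$-form $\alpha$ of weight $1$, and $t\in\R$. The \emph{relaxed equation} is the vanishing of
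\[\Err(\varphi,\Xi,u,\alpha,t)=\Xi-u\Theta(\varphi)+\alpha\wedge\varphi-t\kappa.\]

\begin{prop}\label{approx}
For large $N$ there are $G_N$-invariant data $(\varphi,\Xi,u,\alpha,t)$ on $CM_N$ such that
\[\Err=O(s+\eps s^{-3/5})\quad\text{for }\rho\leq\eps^{2/3},\qquad\Err=O(\eps^2s^{-2})\quad\text{for }\rho\geq\eps^{2/3}.\]
The tensors $g_\varphi-(dr^2+r^2g_\eps)$, $\Xi-\Theta(\varphi)$, $u-1$ and $\alpha$ are $O(\eps^{2/5})$, and $\varphi-T\varphi_0=O(\eps/s)$ for $\rho\geq2\eps$.
\end{prop}
\begin{proof}
\emph{Step 1: inserting the model.} Let $\varphi_\md$ and $\Theta_\md$ be given on $U$ by \eqref{model}, with the forms $\omega_i$ of $\TN_\eps$. This amounts to substituting $V^{-1/2}\vartheta$ for $\theta_0$ and $V^{1/2}dx_i$ for $dx_i$. Hence $\varphi_\md$ is positive, its metric is the cone over $g_\md$, and $\Theta(\varphi_\md)=\Theta_\md$. The forms
\[\Phi^\eps=-(r\ell)^2\sum_i\eta^i\wedge\tau_i,\qquad\Psi^\eps=(r\ell)^4\tau_0-(r\ell)^2\sum_i\eta^{jk}\wedge\tau_i\]
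are smooth and $O(s)$, and they satisfy $d_v\Phi^\eps=\varphi_\md+\eta^{123}$ and $d_v\Psi^\eps=\Theta_\md$.

The same formulas with $\eps=0$ and $\vartheta_0$ define $\Phi^0$ and $\Psi^0$ on $U\subset X$. By \eqref{model}, the differences $K\varphi_0-\Phi^0$ and $K\Theta_0-\Psi^0$ are $O(\rho^2)$. Also $\Phi^\eps=T(\Phi^0+\eps\Phi_1)$, where $\Phi_1=O(1)$ does not depend on $\eps$, and similarly for $\Psi^\eps$.

Let $\Phi_0$ be the primitive of $\varphi_0$ given by Lemma~\ref{primitive}. Define a smooth form on $CM_N$ by
\[\Phi'=\begin{cases}T(\Phi_0+\eps c_0\Phi_1)&\text{for }\rho\geq2\eps,\\-\frac13\iota_R\eta^{123}+\Phi^\eps+c_\eps T(K\varphi_0-\Phi^0)&\text{where }c_0=1.\end{cases}\]
The two expressions agree on the overlap. Define $\Psi'$ in the same way from $\Theta_0$, whose restriction to $C\hat\Sigma$ is zero. Put $(\varphi',\Xi')=(d\Phi',d\Psi')$. By (c), where $c_0=1$,
\begin{equation}\label{inner}
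(\varphi',\Xi')=(\varphi_\md,\Theta_\md)+O(s).
\end{equation}
Near $\hat\Sigma$ the forms $\iota_\xi\Phi_0$ and $\iota_\xi\Psi_0$ are $O(\rho)$. So \eqref{dT} gives, for $\rho\geq2\eps$,
\[(\varphi',\Xi')=T(\varphi_0+\eps\varphi_1,\Theta_0+\eps\Xi_1)+O(\eps^2\rho^{-2}),\]
where $\varphi_1,\Xi_1=O(\rho^{-1})$ do not depend on $\eps$. With $\zeta=\Xi_1-D\Theta_{\varphi_0}(\varphi_1)$ we obtain
\begin{equation}\label{outer}
\Xi'-\Theta(\varphi')=\eps T\zeta+O(\eps^2\rho^{-2}).
\end{equation}
The left side is $O(s)$ by \eqref{inner}. At a given point close to $\hat\Sigma$ we may choose $\eps$ comparable to $\rho^{3/2}$, which shows that $\zeta=O(\rho^{-1/2})$.

\emph{Step 2: a linear problem on $X$.} We look for a $G$-invariant closed pair and a number $t_2$ with
\[\Xi_2+*\varphi_2=t_2\kappa-\zeta.\]
In \eqref{linear}, the operator $\delta d-12$ is $-12$ on closed forms and $\Delta-12$ on coexact forms. By (A) its invariant cokernel is spanned by $\omega$. Since $\int h\omega^3\neq0$, there is a unique $t_2$ for which the equation is solvable.

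A solution $(\varphi_2,\Xi_2)$ is then given by a pseudodifferential operator of order $0$ applied to the right side. Such operators are bounded on $L^5$, and so are their iterated commutators with vector fields. All derivatives of $\zeta$ along fields tangent to $\hat\Sigma$ lie in $L^5$, because $\hat\Sigma$ has codimension $3$. The same therefore holds for the solution. The Sobolev inequality on dyadic shells, rescaled in the normal directions, gives $\varphi_2,\Xi_2=O(\rho^{-3/5})$. With $u_2=u(\varphi_2)$ and $\alpha_2=\alpha(\varphi_2)$ from \eqref{DTheta},
\begin{equation}\label{firstorder}
\zeta+\Xi_2-D\Theta_{\varphi_0}(\varphi_2)-u_2\Theta_0+\alpha_2\wedge\varphi_0-t_2\kappa=0.
\end{equation}

Keep $u_2$, $\alpha_2$ and $t_2$ fixed. Equation \eqref{firstorder} remains true if we add $\Lie_Y(\varphi_0,\Theta_0)$ to $(\varphi_2,\Xi_2)$, for a smooth $G$-invariant vector field $Y$ on $X$. We use this to achieve
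\begin{equation}\label{traces}
\iota_\xi\res\varphi_2=0,\qquad\iota_\xi\res\Xi_2=0.
\end{equation}
By \eqref{mclean} we need a $1$-form $\lambda$ of weight $3$ on $C\Sigma$, transforming under $G$ by $\sgn$, with $d\lambda=-\iota_\xi\res\varphi_2$ and $d*\lambda=\iota_\xi\res\Xi_2$. The first equation is solved by $\lambda=-\frac13\iota_R\iota_\xi\res\varphi_2+d(r^3f)$ for any function $f$. The second then prescribes $(\Delta_\Sigma-12)f$, and it is solvable by (B).

\emph{Step 3: adding the correction.} By \eqref{traces}, Lemma~\ref{primitive} provides primitives of $\varphi_2$ and $\Xi_2$. Multiply their terms $K\varphi_2,K\Xi_2=O(\rho^{2/5})$ by $c_\eps$, apply $T$, and differentiate. This gives a smooth closed pair $(\varphi'',\Xi'')=O(s^{-3/5})$ on $CM_N$. By \eqref{dT} it equals $T(\varphi_2,\Xi_2)+O(\eps\rho^{-8/5})$ for $\rho\geq2\eps$. Set
\[(\varphi,\Xi)=(\varphi',\Xi')+\eps(\varphi'',\Xi''),\quad u=1+\eps c_\eps u_2,\quad\alpha=\eps c_\eps T\alpha_2,\quad t=\eps t_2.\]
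The first estimate for $\Err$ follows from \eqref{inner}, and the second from \eqref{outer} and \eqref{firstorder}. For the remaining claims, compare with $(\varphi_\md,\Theta_\md)$ where $\rho\leq\sqrt\eps$ and with $T(\varphi_0,\Theta_0)$ elsewhere, and use (b).
\end{proof}

\section{Small eigenvalues on $M_N$}\label{sec:spec}

Let $\hat\Omega=O(\eps^{1/2}s^{-2})$ be the multiple of $\Omega$ with $\eps^{-1}\int_{\TN_\eps}|\hat\Omega|^2=1$. This integral is conformally invariant, so the factor $\ell^2$ in $g_\md$ does not affect it. The part of the integral over $\rho\geq\sqrt\eps$ tends to $0$.

Let $\mathcal H^p$ be the Hilbert space of pairs $(\beta,f)$, where $\beta$ is a circle invariant $L^2$ form of degree $p$ on $X$ and $f$ is an $L^2$ form of degree $p-2$ on $\Sigma$. For $p\leq1$ there is no second component. Put
\[I_\eps(\beta,f)=\mathbf 1_{\rho\geq2\sqrt\eps}\,T\beta+\mathbf 1_{\rho\leq\sqrt\eps}\,f\wedge\hat\Omega.\]
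Then $\|I_\eps v\|\leq\|v\|$ and $\|I_\eps v\|\to\|v\|$ for all $v\in\mathcal H^p$, and $*I_\eps(\beta,f)=I_\eps(*\beta,-*f)$. A bounded sequence of forms $\beta_\eps$ on $M_N$ \emph{converges weakly} to $v$ if $I_\eps^*\beta_\eps\rightharpoonup v$. It \emph{converges strongly} if $\|\beta_\eps-I_\eps v\|\to0$.

\begin{lem}\label{compact}
Suppose that $\|\beta_\eps\|+\|d\beta_\eps\|+\|\delta\beta_\eps\|$ is bounded as $\eps\to0$. Then a subsequence converges strongly to some $(\beta,f)$, and along it $d\beta_\eps$ and $\delta\beta_\eps$ converge weakly to $(d\beta,df)$ and $(\delta\beta,\delta f)$.
\end{lem}
\begin{proof}
\emph{Strong convergence.} On compact sets away from $\Sigma$, Rellich's theorem applies. After multiplying by $c_0$, we may thus assume that $\beta_\eps$ is supported in $U$. The Weitzenböck formula for $s\beta_\eps$ and (a) show that $\|s\nabla\beta_\eps\|$ is bounded.

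Let $D_v$ and $D_h$ be the sums of $d_v$ and $d_h$ with their adjoints, formed for the model metric with $\ell=1$. They anticommute, since parallel transport acts on the fibres by isometries. Rescale the components of a form by powers of $\ell$ so that the $L^2$-norms for the two model metrics agree. Then (b) and (c) give
\[d+\delta=D_h+\ell^{-1}D_v+O(s)\nabla+O(1).\]
The anticommutator of the first two terms is a bounded operator composed with $D_v$. Hence
\[\|D_h\beta_\eps\|^2+\|\ell^{-1}D_v\beta_\eps\|^2\leq C+C\|D_v\beta_\eps\|,\]
and both terms on the left are bounded.

Let $f_\eps\wedge\hat\Omega$ be the fibrewise orthogonal projection of $\beta_\eps$. The projection intertwines $D_h$ with $d+\delta$ on $\Sigma$. So $f_\eps$ is bounded in $H^1(\Sigma)$, and a subsequence converges in $L^2$. By Lemma~\ref{hardy}, we can write $\beta_\eps=\tilde f_\eps\wedge\hat\Omega+w_\eps$ with $\|s^{-1}w_\eps\|$ bounded. On $U$ we have $\|s\hat\Omega\|=O(\eps^{1/2})$, so pairing with $\hat\Omega$ over the fibres of $U$ gives $f_\eps-\tilde f_\eps\to0$ in $L^2$. Consequently, for each small $a>0$, the norm of $\beta_\eps-f_\eps\wedge\hat\Omega$ on $\{\rho\leq a\}$ is at most $Ca+o(1)$. This proves strong subconvergence.

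\emph{The differentials.} Let $(\beta',f')$ be a weak limit of $d\beta_\eps$. By \eqref{dT}, $d\beta=\beta'$ away from $\hat\Sigma$. The equation extends across $\hat\Sigma$, since the cutoff functions $c_a$ satisfy $\|dc_a\|_{L^2(X)}\to0$ as $a\to0$.

The smooth closed form $d(\vartheta/V)-F_\Sigma$ on $U$ equals $\Omega+O(\eps/s)$. Multiply it by $c_0$ and by the normalizing constant of $\hat\Omega$, and call the result $\tilde\Omega$. Then $\|d\tilde\Omega\|\to0$, and $q\wedge\tilde\Omega$ converges strongly to $(0,q)$ for every smooth form $q$ on $\Sigma$. Applying Stokes' theorem to $\beta_\eps\wedge q\wedge\tilde\Omega$ and passing to the limit gives $df=f'$. The claim for $\delta$ follows by applying $*$.
\end{proof}

\begin{cor}\label{spectrum}
There is $c>0$ such that the following holds for $(M_N,g_\eps)$ and large $N$.
\begin{enumerate}[\upshape(i)]
\item On $G_N$-invariant coclosed $2$-forms, $\Delta$ has at most one eigenvalue in $[12-c,12+c]$, counted with multiplicity. The corresponding unit eigenforms subconverge strongly to a nonzero multiple of $(\omega,0)$.
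\item On $G_N$-invariant coclosed $1$-forms, $\Delta$ has no eigenvalue in $[10-c,10+c]$.
\item On coclosed $2$-forms, $\Delta$ has at least as many eigenvalues in $[0,6-c]$ as $\Delta_\Sigma$ has in $[0,6)$.
\end{enumerate}
\end{cor}
\begin{proof}
Apply Lemma~\ref{compact} to coclosed eigenforms and to their differentials. Orthonormal eigenforms with eigenvalues tending to $\mu$ subconverge to orthonormal pairs $(\beta,f)$ with $\delta\beta=0$, $\Delta\beta=\mu\beta$ and $\Delta_\Sigma f=\mu f$. If the forms are $G_N$-invariant, then $\beta$ is $G$-invariant and $f$ transforms by $\sgn$, as $\Omega$ does. Coclosed $1$-forms on $X$ with eigenvalue $10$ are Killing. Since the spectra of $X$ and $\Sigma$ are discrete, (A) and (B) give (i) and (ii).

For (iii), let $f$ lie in the span of the eigenfunctions of $\Delta_\Sigma$ with eigenvalue less than $6$. The form $f\tilde\Omega$ and its differential converge strongly to $(0,f)$ and $(0,df)$. Let $d\gamma_\eps$ be its exact part, with $\gamma_\eps$ coclosed. Lemma~\ref{compact} and $b_1(X)=0$ imply $\|\gamma_\eps\|\leq C\|d\gamma_\eps\|$. By the same lemma, every weak limit of $d\gamma_\eps$ has vanishing second component. Hence $\|d\gamma_\eps\|^2=\langle f\tilde\Omega,d\gamma_\eps\rangle\to0$. Now apply the min-max principle to the coclosed forms $f\tilde\Omega-d\gamma_\eps$.
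\end{proof}

The next estimate will show that solutions of the relaxed equation are torsion-free cones.

\begin{lem}\label{gauge}
Let $(\varphi,\Xi)$ be $G_N$-invariant closed pairs whose $C^0$-distance from those of Proposition~\ref{approx} tends to $0$. For large $N$,
\[\|dv\|+\|A\|\leq C\|\pi_7(dv\wedge\Theta(\varphi)-A\wedge\varphi)\|\]
for every $G_N$-invariant function $v$ of weight $0$ and every closed $G_N$-invariant $2$-form $A$ of weight $1$. The same holds if $v=0$ and $A$ has weight $2$.
\end{lem}
\begin{proof}
Let $k\in\{1,2\}$ be the weight of $A$, and let $Q$ be the form on the right. Write $A=d(r^k(\gamma+da))$, where $\gamma$ is a coclosed $1$-form and $a$ is a function on $M_N$. We may assume that $a$ and $v$ have mean zero. Then
\[\|A\|^2=k^2\|\gamma\|^2+k^2\|da\|^2+\|d\gamma\|^2,\qquad A=d\alpha'\ \text{ with }\ \alpha'=r^k\gamma-kr^{k-1}a\,dr.\]
By \eqref{alg1} we have, with respect to $g_\varphi$,
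\[(3|dv|^2+2|A_7|^2+|A_{14}|^2)\vol=|Q|^2\vol+4\,dv\wedge A\wedge\Theta(\varphi)-A\wedge A\wedge\varphi.\]
Replacing $\Theta(\varphi)$ by $\Xi$ causes an error that can be absorbed on the left. The last two terms then become $d\eta$ with $\eta=4vA\wedge\Xi-\alpha'\wedge A\wedge\varphi$. Since $\int_{M_N}\iota_Rd\eta=(2k+3)\int_{M_N}\eta$, we obtain
\begin{equation}\label{garding}
\|dv\|+\|A\|\leq C(\|Q\|+\|v\|+\|a\|+\|\gamma\|).
\end{equation}

If the lemma fails, there is a sequence with $N\to\infty$, $\|Q\|\to0$ and $\|v\|+\|dv\|+\|a\|+\|A\|=1$. By Lemma~\ref{compact}, $(v,a,\gamma)$ subconverges strongly to $G$-invariant data $(v_0,a_0,\gamma_0)$ on $X$. The corresponding form $A_0$ satisfies $\pi_7(dv_0\wedge\Theta_0-A_0\wedge\varphi_0)=0$.

This says that $*dv_0$ is a constant multiple of the closed form $A_0\wedge\Theta_0$. So $v_0$ is harmonic on $X$, and $v_0=0$. Then $A_0$ has type $14$, and $*A_0=-A_0\wedge\varphi_0$ is closed. By \eqref{coneeig}, $\gamma_0+da_0$ is coclosed with eigenvalue $k(k+3)$. The eigenvalue $4$ is excluded by Bochner's formula, since the Ricci curvature is $5$. The eigenvalue $10$ is excluded by (A). Thus $\gamma_0=0$ and $a_0=0$, which contradicts \eqref{garding} and the normalization.
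\end{proof}

\section{Deformation to a Gray structure}\label{sec:deform}

\subsection{The linear problem}

For a large fixed integer $k$, let
\[\|\beta\|_k=\eps^{-3/2}\sum_{j+|I|\leq k}\eps^j\|\nabla^j\Lie_I\beta\|.\]
Near any point $p$, two of the fields defining $\Lie_I$ are uniformly independent. Apply the one-dimensional Sobolev inequality along their flow lines and integrate over the ball $B_\eps(p)$. This gives
\[\int_{B_\eps(p)}|\beta|^2\leq C\eps^2\sum_{|I|\leq2}\int_{M_N}|\Lie_I\beta|^2=C\eps^3\sum_{|I|\leq2}\|\Lie_I\beta\|^2.\]
Combining it with the Sobolev inequality on that ball, we get $\sup|\beta|\leq C\|\beta\|_6$. So for large $k$ the norm $\|\cdot\|_k$ satisfies the usual estimates for products and for composition with smooth functions, uniformly in $N$.

\begin{prop}\label{inverse}
For large $N$ there is a linear map that assigns to each $G_N$-invariant $4$-form $\zeta$ of weight $4$ an invariant closed pair $(\dot\varphi,\dot\Xi)$ and a number $\dot t$ with
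\[\dot\Xi+*\dot\varphi-\dot t\kappa=\zeta,\qquad\|\dot\varphi\|_k+\|\dot\Xi\|_k\leq C\|\zeta\|_k.\]
\end{prop}
\begin{proof}
Consider \eqref{linear} for $\zeta+\dot t\kappa$. If the eigenform of Corollary~\ref{spectrum}(i) exists, choose $\dot t$ so that the right side is orthogonal to it. Otherwise put $\dot t=0$. As the eigenform subconverges to a multiple of $\omega$ and $\int h\omega^3\neq0$, we have $|\dot t|\leq C\|\zeta\|$. The spectral gap then gives a solution with $\|b\|+\|db\|\leq C\|\zeta\|$. So $\|\dot\varphi\|+\|\dot\Xi\|\leq C\|\zeta\|$.

For the derivatives we use an estimate that needs no invariance. Take the closed part of the second equation in \eqref{linear}, and also its inner product with $b$. For any closed pair this yields
\begin{equation}\label{apriori}
\|\dot\varphi\|\leq C(\|\dot\Xi+*\dot\varphi\|+\|b^{\mathrm{co}}\|),
\end{equation}
where $b^{\mathrm{co}}$ is the coexact part of $b$ and $C$ is universal.

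If $Y$ is one of our vector fields, then $\Lie_Y(\dot\varphi,\dot\Xi)$ is a closed pair with potential $\Lie_Yb$. By Cartan's formula, $\|(\Lie_Yb)^{\mathrm{co}}\|\leq\|\iota_Ydb\|\leq C\|\dot\varphi\|$. By (a), the operators $\Lie_I*$ are $O(1)$. So \eqref{apriori} and induction give
\[\|\Lie_I\dot\varphi\|\leq C\sum_{|J|\leq|I|}\|\Lie_J\zeta\|.\]
Finally, $\dot\varphi$ solves the elliptic system $d\dot\varphi=0$, $d*\dot\varphi=d(\zeta+\dot t\kappa)$. Interior estimates on balls of radius $\eps$, applied to this system and its Lie derivatives, bound the derivatives $\eps^j\nabla^j$.
\end{proof}

\subsection{Proof of Theorem~\ref{glue}}

\emph{Solving the relaxed equation.} Let $(\varphi,\Xi,u,\alpha,t)$ be as in Proposition~\ref{approx}, with error $\Err_0$. Integrating the two bounds for $\Err_0$ gives
\[\eps^3\|\Err_0\|_k^2\leq C\int_0^{\eps^{2/3}}(s^2+\eps^2s^{-6/5})s^2\,d\rho+C\int_{\eps^{2/3}}^\infty\eps^4\rho^{-2}\,d\rho\leq C\eps^{16/5}.\]
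Thus $\|\Err_0\|_k\leq C\eps^{1/10}$.

For an unknown $\zeta$, take $(\dot\varphi,\dot\Xi,\dot t)$ from Proposition~\ref{inverse}. By \eqref{DTheta},
\[\Err\big(\varphi+\dot\varphi,\ \Xi+\dot\Xi,\ u+u(\dot\varphi),\ \alpha+\alpha(\dot\varphi),\ t+\dot t\big)=\Err_0+\zeta+\mathcal Q(\dot\varphi).\]
Here $\mathcal Q$ is a smooth pointwise function with $\mathcal Q(0)=0$. Its linear part is
\[(*_\varphi-*)\dot\varphi-(u-1)D\Theta_\varphi(\dot\varphi)+\alpha\wedge\dot\varphi,\]
whose coefficients are $O(\eps^{2/5})$. On the ball $\|\zeta\|_k\leq2\|\Err_0\|_k$, the map $\zeta\mapsto-\Err_0-\mathcal Q(\dot\varphi)$ therefore has Lipschitz constant at most $C\eps^{1/10}$. For large $N$ it has a fixed point. The resulting $\dot\varphi$ is smooth, because it solves the quasilinear elliptic system $d\dot\varphi=0$, $d(*\dot\varphi+\mathcal Q(\dot\varphi))=d(\dot t\kappa-\Err_0)$.

We rename the corrected data $(\varphi,\Xi,u,\alpha,t)$. They are $G_N$-invariant, Lemma~\ref{gauge} applies to them, and
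\begin{equation}\label{relaxed}
\Xi=u\Theta(\varphi)-\alpha\wedge\varphi+t\kappa.
\end{equation}

\emph{The solution is torsion-free.} Put $A=d\alpha$. Differentiating \eqref{relaxed} gives
\begin{equation}\label{drelaxed}
u\,d\Theta(\varphi)+du\wedge\Theta(\varphi)-A\wedge\varphi+t\,d\kappa=0.
\end{equation}
The first term has no component of type $7$. So Lemma~\ref{gauge} yields $\|du\|+\|A\|\leq C|t|$.

To bound $t$ in turn, define for $4$-forms of weight $4$
\[\mathcal N(\zeta)=\eps^{-1}\int_{M_N}4\,\iota_R\varphi\wedge\zeta+3\,\varphi\wedge\iota_R\zeta.\]
If $\zeta$ is closed, the integrand is $d(\iota_R\varphi\wedge\iota_R\zeta)$, so $\mathcal N(\zeta)=0$. By \eqref{alg2}, also $\mathcal N(u\Theta(\varphi))=0$. The form $\alpha-\iota_RA=d\iota_R\alpha$ is closed. Hence \eqref{relaxed} and \eqref{alg2} give
\[t\,\mathcal N(\kappa)=\mathcal N(\iota_RA\wedge\varphi)=\frac7\eps\int_{M_N}\iota_RA\wedge\iota_R\varphi\wedge\varphi=\frac{14}\eps\int_{M_N}\iota_RA\wedge R^\flat\wedge\Theta(\varphi),\]
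where $R^\flat$ is taken with respect to $g_\varphi$. The restriction of $R^\flat$ to $\{r=1\}$ tends to zero uniformly, as $g_\varphi$ approaches a cone metric. On the other hand, $\mathcal N(\kappa)\to4\int_Xh\omega^3>0$. So $|t|\leq o(1)\|A\|\leq o(1)|t|$. For large $N$ we conclude that $t$, $A$ and $du$ vanish, and \eqref{drelaxed} becomes $d\Theta(\varphi)=0$.

\emph{The solution is a cone.} Since $\varphi$ is parallel and $\Lie_R\varphi=3\varphi$, the endomorphism $\nabla R-\mathrm{Id}$ lies in $\mathfrak g_2$. Thus $dR^\flat$ is a closed invariant $2$-form of weight $2$ and type $14$. It vanishes by Lemma~\ref{gauge}. Hence $\nabla R=\mathrm{Id}$, and $\{|R|=1\}\cong M_N$ is a Gray manifold. Its metric $g_N$ is induced by $|R|^{-2}g_\varphi$ on the quotient of the tangent bundle by $R$, so it is $(1+o(1))$-bi-Lipschitz to $g_\eps$.

\emph{The properties.} This comparison gives (i). By Dodziuk's theorem, the eigenvalue counts of Corollary~\ref{spectrum} hold for $g_N$ with $c/2$ in place of $c$. The fundamental form of $g_N$ is coclosed with eigenvalue $12$, so (A) follows. Lemma~\ref{coindex} gives (iii).

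Finally, decompose a complexified eigenspace under the circle action. If $\Lie_\xi\beta=\ii jN\beta$ with $j\in\Z$, then Cartan's formula and $|\xi|\leq C$ give
\[|j|N\|\beta\|^2\leq C\|\beta\|(\|d\beta\|+\|\delta\beta\|).\]
For eigenvalues at most $12$ and large $N$, this forces $j=0$. This completes the proof of (ii).\qed

\section{Case-by-case construction}\label{sec:examples}

\subsection{The homogeneous $S^3\times S^3$}

Let $X=\SU(2)^3/\Delta\SU(2)$, with $\SU(2)$ the unit quaternions. Its Killing fields form the Lie algebra $\mathfrak{su}(2)^3$.

\begin{lem}\label{nondeg}
Every coclosed $2$-form on $X$ with $\Delta b=12b$ is a multiple of $\omega$.
\end{lem}
\begin{proof}
By \eqref{coneeig}, $r^3b$ is harmonic. So $\pi_7(r^3b)=\iota_Y\varphi_0$, where $Y^\flat$ is harmonic of weight $2$. The divergence of $Y$ is harmonic of weight $0$, hence constant. After subtracting a multiple of $\omega$ from $b$, we may assume that it is zero. Then $dY^\flat$ is coclosed. By \eqref{coneeig}, $Y^\flat=r^2\gamma+d(r^2f)$, where $\gamma$ is Killing and $\Delta f=14f$.

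The eigenvalues on functions are Casimir constants $\frac32\sum a_i(a_i+2)$ with integers $a_i$, see \cite[Sec.~4.1]{schwahn}. So $f=0$, and $Y$ is a Killing field of $X$. It preserves $\omega$, so $3\iota_Y\psi^+=-d\iota_Y\omega$ is $L^2$-orthogonal to $b$. Since $\langle b,\iota_Y\psi^+\rangle=3|Y|^2$, we get $Y=0$. Therefore $b\in E(12)$, and this space is trivial by \cite{MS}.
\end{proof}

Thus (A) holds for every closed subgroup of $\SU(2)^3$ that fixes no nonzero vector of $\mathfrak{su}(2)^3$.

Let $S^1=\{e^{\ii t}\}$ act on the first factor. Put $v=g_1^{-1}\ii g_1$. The map
\[[g_1,g_2,g_3]\mapsto(x,n)=(g_2g_3^{-1},\,g_2vg_3^{-1})\]
identifies $B$ with the unit tangent bundle of $S^3$. The last two factors act through $\SO(4)$. The element $\sigma=(\jj,1,1)$ acts by $(x,n)\mapsto(x,-n)$ and has $\sgn(\sigma)=-1$.

For a tangent vector with components $A_i=g_i^{-1}\dot g_i$, put $a=A_1-\frac12(A_2+A_3)$ and $b=A_2-A_3$. The Gray metric is $\frac19(4|a|^2+3|b|^2)$. Up to sign, $J$ maps $(2a,\sqrt3b)$ to $(-\sqrt3b,2a)$. The distribution $\mathcal D$ is given by $a,b\perp v$. Under $y\mapsto g_2yg_3^{-1}$, the vectors $b$ and $2v\times a$ correspond to $\dot x$ and to the covariant derivative $Dn$. So $\mathcal D=\{\dot x\perp n\}$, the form $\omega(\xi,\cdot)$ is a constant multiple of $\langle n,dx\rangle$, and on $\mathcal D$
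\begin{equation}\label{JB}
g_B=\tfrac19\big(3|\dot x|^2+|Dn|^2\big),\qquad J(\dot x,Dn)=\pm\big(\tfrac1{\sqrt3}\,n\times Dn,\ \sqrt3\,n\times\dot x\big).
\end{equation}

\begin{rem}
By \eqref{JB}, the Gauss lift of a surface in $S^3$ is horizontal exactly if the product of its principal curvatures is $3$. Such surfaces are parallel, at distance $\pi/6$, to surfaces of mean curvature $1/\sqrt3$. The description of surfaces of constant extrinsic curvature as pseudoholomorphic curves is due to F.~Labourie \cite{labourie}.
\end{rem}

\begin{lem}\label{topology}
Let $\Sigma\subset B$ be a $G$-invariant horizontal curve, and suppose that $\sgn$ is nontrivial. Then \textup{(C)} holds. Moreover:
\begin{enumerate}[\upshape(i)]
\item If $\Sigma$ consists of $2k$ spheres, each generating $H_2(B;\Z)$, then $b_2(M_N)=2k-1$ and $b_3(M_N)=0$. For $k=1$, $M_N\cong S^2\times S^4$.
\item If $\Sigma$ is a torus, then $M_N\cong(S^2\times S^4)\#(S^3\times S^3)\#(S^3\times S^3)$.
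\end{enumerate}
\end{lem}
\begin{proof}
We use integer coefficients. We have $B\cong S^2\times S^3$, and $G$ acts on $H^2(B)=\Z e_0$ by $\sgn$. As $G$ preserves the oriented surface $\Sigma$, it follows that $[\Sigma]=0$. So there is a class $e$ with value $1$ on all linking spheres. The map $g\mapsto\sgn(g)g^*e-e$ is a continuous homomorphism from the compact group $G$ to $\Z e_0$, hence zero. This proves (C).

For a semifree circle action on $M$ with quotient $Q$ and fixed set $F$, the Leray spectral sequence gives an exact sequence
\begin{equation}\label{gysin}
\cdots\to H^p(Q)\to H^p(M)\to H^{p-1}(Q,F)\to H^{p+1}(Q)\to\cdots.
\end{equation}
For $M_N\to B$, the map $H^1(B,\Sigma)\to H^3(B)$ sends the class of a component of $\Sigma$ to its Poincaré dual, up to sign. In case (i) we obtain $H^2(M_N)=\Z^{2k-1}$ and $H^3(M_N)=0$. In case (ii) we obtain $H^2(M_N)=\Z$ and $H^3(M_N)=\Z^4$. In both cases the homology is torsion-free.

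If $b_2=1$, an element with $\sgn=-1$ preserves the orientation of $M_N$ and acts by $-1$ on $H^2(M_N)=H^2(B)$. So the cubic form and $p_1$ vanish. Also $M_N$ is spin whenever Theorem~\ref{glue} applies, which is the only case we use. By C.~T.~C.~Wall's theorem \cite{wall}, a closed simply connected spin $6$-manifold with torsion-free homology is determined by $b_3$ together with $H^2$, its cubic form and $p_1$. The diffeomorphisms follow.
\end{proof}

\subsection{Spheres}

For $p\in S^3$ let
\[\Sigma_\pm(p)=\{(x,n)\in B\mid\sqrt3\,x\mp n=2p\}.\]
These are the two Gauss lifts of the sphere of radius $\pi/6$ about $p$. On them $Dn=\pm\sqrt3\,\dot x$. By \eqref{JB} they are horizontal curves, and they are round spheres of squared radius $\frac16$. So the eigenfunctions with eigenvalue $12$ are the linear functions on $T_pS^3$. Each $\Sigma_\pm(p)$ generates $H_2(B)$, and $\sigma$ exchanges $\Sigma_+(p)$ and $\Sigma_-(p)$. Spheres of the same sign with different centres are disjoint. The spheres $\Sigma_+(p)$ and $\Sigma_-(p')$ can meet only if $\langle p,p'\rangle=\frac12$.

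Write $S^3\subset\C\oplus\C$ and fix $k\geq1$. Let $\phi=\pi/k$ if $6$ divides $k$, and $\phi=0$ otherwise. With $p_j=(0,e^{2\pi\ii j/k})$, the union
\[\Sigma=\bigcup_{j=1}^k\Sigma_+(p_j)\cup\Sigma_-(e^{\ii\phi}p_j)\]
is disjoint. Let $G$ be its stabilizer in the normalizer of $S^1$ in $\SU(2)^3$. It contains the product of $\sigma$ with the rotation of the second summand by $\phi$. It also contains the rotations of the first summand and the maps $(z_1,z_2)\mapsto(\bar z_1,e^{4\pi\ii j/k}\bar z_2)$.

These elements and $S^1$ fix no nonzero vector of $\mathfrak{su}(2)^3$, which gives (A). The stabilizer of $p_j$ in $\ker\sgn$ fixes no nonzero vector of $T_{p_j}S^3$, which gives (B). So Theorem~\ref{glue} and Lemma~\ref{topology} yield the first family of Theorem~\ref{thm1}. Infinitely many of its members are non-isometric, because their volumes tend to $0$.

For odd $k$, the group $G$ contains $\sigma$, which acts freely on $B$. A lift of $\sigma$ to a circle bundle reverses the circle, so its square is $\pm1$. These signs multiply under tensor products, and on $X$ the square is $-1$. Hence for one parity of $N$ the lift to $M_N$ is a free involution. The quotient is a Gray manifold with $\chi=2k$.

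\subsection{Tori of revolution}

Let $\R^3=\R\oplus\C\subset\C\oplus\C$ and $E=(1,0)$. For an oriented orthonormal frame $(x,y,n)$ of $\R^3$, put $p=\langle x,E\rangle$, $w=\langle y,E\rangle$ and $q=\langle n,E\rangle$. Consider the system
\[x'=qy,\qquad n'=3py,\qquad y'=-qx-3pn,\]
where the prime denotes $d/dt$. Rotating a solution $(x,n)$ by the angle $\phi$ in the first summand sweeps out a surface in $B$. Its tangent plane is spanned by $(qy,3py)$ and $(p\,\ii E,q\,\ii E)$. By \eqref{JB} it is horizontal, with metric
\begin{equation}\label{torusmetric}
\tfrac19(q^2+3p^2)(3\,dt^2+d\phi^2).
\end{equation}
These surfaces correspond to the classical rotational surfaces of constant mean curvature, see \cite{AL}.

We have $p'=qw$, $q'=3pw$ and $w'=-4pq$. For $0<a<1$ there is a solution with
\[p=\tfrac a2\sin\psi,\qquad w=a\cos\psi,\qquad q=\sqrt{1-a^2+\tfrac34a^2\sin^2\psi},\qquad\psi'=2q.\]
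The azimuth of $x$ about $E$ has derivative $q^2/(1-p^2)$. During one period of $(p,w,q)$, the frame therefore rotates about $E$ by the angle
\[\Lambda(a)=\int_0^{2\pi}\frac{q\,d\psi}{2(1-p^2)}.\]
This tends to $\pi$ as $a\to0$. As $a\to1$ it tends to $2\sqrt3\int_{-1}^1(3+z^2)^{-1}dz=2\pi/3$. So $\Lambda'\neq0$ on some compact subinterval of $(0,1)$. In this interval choose $a$ such that $\Lambda(a)/2\pi$ is rational, with large reduced denominator $m$. The solution then closes up after $m$ periods. Since $q>0$, different points of the closed curve lie on different rotation orbits. We obtain an embedded horizontal torus $\Sigma$.

Let $G$ be its stabilizer in the normalizer of $S^1$. It contains the rotations of the first summand. Choose $t=0$ so that $w(0)=0$, and rotate the second summand so that $x(0)$ and $n(0)$ are real. By uniqueness of solutions, complex conjugation preserves $\Sigma$ and acts by $t\mapsto-t$. After half a period, $(p,w,q)$ has become $(-p,-w,q)$ and the azimuth has increased by $\Lambda/2$. So $G$ also contains the product of $\sigma$ with $(z_1,z_2)\mapsto(-z_1,e^{\ii\Lambda/2}z_2)$. As before, (A) and (C) follow.

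A function as in (B) depends only on $t$ and is even. It solves the second order linear equation $\Delta_\Sigma f=12f$. By Section~\ref{sec:curves}, two solutions on $\R$ are
\[f_1=\langle n,E\times x\rangle=-w,\qquad f_2=\langle n,\partial_ax\rangle,\]
which come from rotating about $E$ and from varying $a$. Translation by one period fixes $f_1$ and adds $\Lambda'(a)f_1$ to $f_2$. So the only solutions on the closed curve are the multiples of $f_1$, and $f_1$ is odd. This proves (B).

The conformal factor in \eqref{torusmetric} is bounded below independently of $m$, and the $t$-circle has length at least $m\pi$. Testing with trigonometric functions of $t$ shows that the number of eigenvalues of $\Delta_\Sigma$ in $[0,6)$ tends to infinity with $m$. Theorem~\ref{glue}(iii) and Lemma~\ref{topology}(ii) now give Theorem~\ref{thm2}. They also give the members of the second family of Theorem~\ref{thm1} with $\chi=0$.

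\subsection{Curves of higher genus}

Fix $m\geq1$. We apply Theorem~\ref{glue} twice.

\emph{The first step.} The torus $T^2=\{(e^{\ii t_1},e^{\ii t_2},1)\}$ acts freely on $X$. The quotient is $Q=S^2\times S^2$, with coordinates $n_i=g_3g_i^{-1}\ii g_ig_3^{-1}$ for $i=1,2$. The third factor of $\SU(2)^3$ acts on $Q$ by simultaneous rotations. The element $\varsigma=(\jj,\jj,\kk)$ inverts $T^2$ and acts on both spheres as the reflection in the equator $S=S^2\cap\kk^\perp$.

Choose equally spaced points $p_1,\dots,p_m\in S$, and let $\mathcal C\subset Q$ be the union of the circles
\[\mathcal C_j=\{n_2=p_j,\ n_1\perp p_j\}.\]
The preimage of $\mathcal C_j$ in $B$ is the unit normal bundle of a Hopf great circle in $S^3$. By \eqref{JB} it is a horizontal torus with metric $\frac19(3\,dt^2+d\phi^2)$, where $t$ and $\phi$ have period $2\pi$. The second circle of $T^2$ translates $t$ and $\phi$ at unit speed. So the $T^2$-invariant eigenfunctions are the harmonics of degree $l$ on $\mathcal C_j$, with eigenvalue $3l^2+9l^2=12l^2$.

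Let $\Sigma$ be the union of these tori. Let $G$ be generated by $T^2$, by $\varsigma$, and by the elements of the third factor that rotate by $\pi$ about one of the $p_j$. The rotation about $p_j$ is the antipodal map of $\mathcal C_j$, so (B) holds. Conditions (A) and (C) follow from Lemmas~\ref{nondeg} and~\ref{topology}. Fix a large $N$, and let $X'=M_N$ be the resulting Gray manifold.

\emph{The second circle and its curve.} The identity component $T'$ of $G_N$ is a $2$-torus with $X'/T'=Q$. Choose a circle $S'\subset T'$ complementary to the first circle. It acts freely on $B$, hence on $X'$. Put $B'=X'/S'$. The first circle acts semifreely on $B'$, with quotient $Q$ and fixed set $\mathcal C$.

An element $g\in G_N$ acts on the Lie algebra of $T'$ with finite order, by a triangular matrix whose diagonal entries both equal $\sgn(g)$. So it acts by $\sgn(g)$, and $S'$ is normal.

Denote a lift of $\varsigma$ to $G_N$ by the same letter. It inverts $T'$ and preserves the orbits over $S\times S$, so it has fixed points on each of them. Since $\varsigma^2\in T'$ and some of these orbits are free, $\varsigma^2=1$. Let
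\[\Sigma'=\{y\in B'\mid\varsigma y=y\},\qquad G'=\{g\in G_N\mid g\varsigma g^{-1}\in S'\varsigma\}.\]
The group $G'$ contains $S'$ and $\varsigma$, and it preserves $\Sigma'$. We have $G_N=T'G'$, because $\varsigma$ is central in $G_N/T'$ and $z\varsigma z^{-1}=z^2\varsigma$ for $z\in T'$.

The set $\Sigma'$ is the image of the fixed set of $\varsigma$ in $X'$. At a fixed point, $d\varsigma$ is a nontrivial involution in $\SU(3)$ that reverses the generator of $S'$. Its fixed space is therefore a complex line orthogonal to that generator. So $\Sigma'$ is a horizontal curve.

The projection $\Sigma'\to S\times S$ is a double covering away from the $2m$ points of $\mathcal C\cap(S\times S)$, and each of these points has a single preimage. Hence $\Sigma'$ is connected and $\chi(\Sigma')=-2m$.

\emph{The conditions for $(X',G',\Sigma')$.} By Theorem~\ref{glue}(ii), a $G'$-invariant eigenform with eigenvalue $10$ or $12$ is invariant under $T'$, hence under $G_N$. So (A) holds. Condition (B) holds because $\varsigma$ acts trivially on $\Sigma'$ and has $\sgn(\varsigma)=-1$.

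For (C), we again use integer coefficients. The sequence \eqref{gysin} gives
\[0\to H^2(Q)\to H^2(B')\to H^1(Q,\mathcal C)\to0,\]
where the map to $H^1(Q,\mathcal C)$ is evaluation on the spheres that lie over arcs with endpoints in $\mathcal C$. It also embeds $H^3(B')\cong H_2(B')$ into the torsion-free group $H^2(Q,\mathcal C)$. The involution $\varsigma$ acts by $-1$ on $H^2(Q)$. It acts by $-1$ on the quotient as well, since it preserves each $\mathcal C_j$ and reverses the circle. So it acts by $-1$ on $H^2(B')$ and on $H_2(B')$. As it fixes $[\Sigma']$, this class is zero.

Let $e$ be a class on $B'\setminus\Sigma'$ with value $1$ on the linking sphere. The spheres $P_\pm=\{\pm\kk\}\times S^2\subset Q$ avoid $S\times S$ and meet each $\mathcal C_j$ in one point. Thus $H_1(P_+,P_+\cap\mathcal C)\cong H_1(Q,\mathcal C)$. After adding a class from $H^2(B')$, we may assume that $e$ vanishes on the spheres over arcs in $P_+$.

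The class $\varsigma^*e+e$ lies in $H^2(B')$ and is $\varsigma$-invariant, so it is zero. Hence $e$ vanishes on the spheres over arcs in $P_-$ too. Since $G'$ permutes $P_+$ and $P_-$, the cocycle $g\mapsto\sgn(g)g^*e-e$ takes values in $H^2(Q)$. On that group $G'$ acts by $\sgn$. So the cocycle is a homomorphism from a compact group to $\Z^2$, and it vanishes. This proves (C).

Theorem~\ref{glue} now gives infinitely many simply connected Gray manifolds with $\chi=-2m$. As $\Sigma'$ is connected, \eqref{gysin} shows that they have $b_2=b_2(B')=m+1$, and so $b_3=4m+4$.

The two families and the free quotients realize the Euler characteristics $4k$, $-2m$, and $2k$ for odd $k$, that is, all even integers. Theorem~\ref{thm1} is proved.

\end{document}
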